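# Conformal removability of geometrically finite Julia sets and limit sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Julia sets of geometrically finite rational maps, and which limit sets of geometrically finite Kleinian groups, are conformally removable. The criterion is topological and is the same for maps and groups. For kissing reflection groups and critically fixed anti-rational maps it becomes a finite test on a plane graph.

## 1. Introduction

A compact set $K\subset\hat{\mathbb C}$ is *conformally removable* if every homeomorphism of $\hat{\mathbb C}$ that is conformal off $K$ is Möbius. A compact $K\subset\mathbb C$ is *Sobolev removable* if every continuous function on $\mathbb C$ that lies in $W^{1,2}(\mathbb C\setminus K)$ lies in $W^{1,2}(\mathbb C)$. A *David homeomorphism* is an orientation-preserving $W^{1,1}$ homeomorphism of $\hat{\mathbb C}$ whose dilatation $Q$ satisfies $\int e^{\alpha Q}<\infty$ for some $\alpha>0$.

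Throughout, $K\ne\hat{\mathbb C}$ is one of the following sets, normalized so that $K\subset\mathbb C$. We put $\Omega=\hat{\mathbb C}\setminus K$, and $E\subset K$ is a countable exceptional set.

* $K$ is the Julia set of a geometrically finite rational map $f$, meaning that every critical point in $K$ has a finite orbit. Then $E$ is the set of preperiodic points in $K$. Anti-rational maps are included through their second iterates.
* $K$ is the limit set of a nonelementary geometrically finite Kleinian group $\Gamma$, with torsion and reflections allowed. Then $E$ is the set of fixed points of elements of infinite order.

### Previous results

Jones [J] proved removability for subhyperbolic polynomials, and Jones and Smirnov [JS] for Collet–Eckmann polynomials. Younsi asked about limit sets of reflection groups (see [LMMN]). Lyubich, Merenkov, Mukherjee and Ntalampekos [LMMN] proved removability for necklace reflection groups, whose contact graphs are outerplanar, and for connected Julia sets of geometrically finite polynomials. Luo, Mj and Mukherjee [LMM] added geometrically finite Bers boundary groups of closed surfaces. In all these cases $K$ is the boundary of a single component of $\Omega$.

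In the other direction, Ntalampekos proved that the Sierpiński gasket and all Sierpiński carpets are non-removable [N19, N21]. He recently extended this to all packings whose members pairwise share only countably many boundary points [N26, Theorem 1.9], using the following result.

**Theorem N.** *Suppose a compact set $X\subset\mathbb C$ is (i) Sobolev removable or (ii) conformally removable. Then, for any two disjoint nondegenerate continua, the curves joining them that meet $X$ in a countable set have the same conformal modulus as all curves joining them.*

Part (i) is in [N26, Theorem 1.1]. Part (ii) is in [N26, Theorem 1.5] and relies on Theorem 5.1 of the OpenAI preprint [O]. The converses also hold. They characterize removability by a metric condition, but do not say which Julia sets or limit sets satisfy it.

### New results

**Theorem A.** *The following are equivalent.*

1. *Any two points of $\Omega$ are joined by a path that avoids $E$ and meets $K$ in a countable set.*
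2. *The same holds with $E$ replaced by any countable subset of $K$.*
3. *$K$ is Sobolev removable.*
4. *$\Psi(K)$ is conformally removable for every David homeomorphism $\Psi$.*
5. *$K$ is conformally removable.*
6. *$h(K)$ is conformally removable for some homeomorphism $h$ of $\hat{\mathbb C}$.*

So among these sets removability is a topological invariant of the pair $(\hat{\mathbb C},K)$. For general compact sets this fails, since there are non-removable Jordan curves.

For a group $\Gamma$, call a $\Gamma$-invariant equivalence relation on the components of $\Omega$ *closed* if two classes coincide whenever their stabilizers have nonelementary intersection. An intersection of closed relations is closed, so there is a smallest one. Call its classes *clusters*.

**Theorem B.** *The limit set of $\Gamma$ satisfies (1)–(6) if and only if there is exactly one cluster.*

A *kissing reflection group* is generated by the reflections in the circles of a finite connected circle packing with at least three circles. Let $\mathcal G$ be the plane contact graph of the packing. List the vertex sets of the faces of $\mathcal G$. As long as two members of the list share at least three vertices, replace them by their union. Say that $\mathcal G$ *collapses* if one member remains.

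**Theorem C.** *The limit set of a kissing reflection group satisfies (1)–(6) if and only if $\mathcal G$ collapses. If $\mathcal G$ is 2-connected, the same test decides conformal removability of the Julia set of the corresponding critically fixed anti-rational map, and of all its David images.*

For example, the complete bipartite graph $K_{2,3}$ collapses although it is not outerplanar. The tetrahedral graph, which gives the Apollonian gasket, does not collapse. It does collapse once a single edge is subdivided.

**Dependence on recent preprints.** The main work is (1) $\Rightarrow$ (3), (4), (5), which does not use Theorem N. Part (i) is used only for (3) $\Rightarrow$ (2), and part (ii) only for (6) $\Rightarrow$ (2). Thus the classification of Sobolev removable sets is independent of [O].

### Method and credit

The starting point is the idea of Lodge, Lyubich, Merenkov and Mukherjee [LLMM]. A Kleinian group can act on its limit set as an expanding map does on its Julia set, and the natural equivalence between the two is David rather than quasiconformal. We isolate the expansion that groups and maps share, and make every estimate in $L^p$ with $p<2$, so that it survives their David surgery. Their correspondence, as extended in [LLM, LMMN], then carries a computation in a free product over to Julia sets and to the Schwarz reflection limit sets produced by the surgery.

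The use of thick boundary intersections to build surrounding loops appears in the work of Kavvadias, Miller and Schoug on SLE [KMS]. The covering argument in §3 follows Heinonen and Koskela [HK], and the deduction of (4) from a Sobolev statement follows [LMMN]. Paths meeting a Julia set countably often, with no condition on $E$, characterize the crochet maps of [DHS]. Lemma 5.1 adapts classical arguments of Ahlfors, Bers and Maskit.

## 2. Linking

Derivatives and areas on $\hat{\mathbb C}$ are spherical. On bounded sets we use the comparable Euclidean quantities. A *$K$-map* is a univalent map $\varphi:W\to\hat{\mathbb C}$ with $\varphi^{-1}(K)=K\cap W$. Recall that $K$ is nowhere dense.

A geometrically finite map has no rotation domains and no irrationally indifferent cycles. For such a map the Shrinking Lemma [LM] reads as follows. If $B\Subset B'$ are discs, then the components of $f^{-n}(B)$ lying in components of $f^{-n}(B')$ of degree at most $d$ have diameters tending to $0$ uniformly.

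**Lemma 2.1.** *For each $x\in K\setminus E$ there are a disc $B=B(z,R)$ and $K$-maps $g_n:B\to\mathbb C$ with $\operatorname{diam}g_n(B)\to0$ and $x=g_n(x_n)$, where the points $x_n$ are distinct and tend to $z$. Moreover, $K$ has area zero.*

*Proof.* In the rational case, the closure $\overline P$ of the postcritical set meets $K$ in a finite set. If the orbit of $x$ accumulated only there, it would converge to a repelling or parabolic cycle. An orbit in $K$ can do so only by landing on the cycle. Hence $x_n=f^{k_n}(x)\to z\notin\overline P$ for some $k_n\to\infty$. Let $g_n$ be the corresponding inverse branches on a small disc about $z$.

In the group case, pass to a torsion-free, orientation-preserving subgroup of finite index. The point $x$ is conical [BM]: there are distinct $\gamma_n$ with $\gamma_nx\to z$ and $\gamma_n\to z'\neq z$ locally uniformly off $x$. Take $g_n=\gamma_n^{-1}$ on a small disc about $z$.

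In both cases the $x_n$ are distinct because $x\notin E$. Since $\frac12B$ contains a disc in $\Omega$, Koebe's theorem shows that $x$ is not a density point of $K$. ∎

For $W$ open, let $\mathcal F(W)$ consist of the continuous maps $F:W\to\mathbb C$ in $W^{1,1}_{\rm loc}(W\setminus K)$ such that $\operatorname{diam}F(D)=\operatorname{diam}F(\partial D)$ for every closed Jordan region $D\subset W\setminus K$. The last condition holds for embeddings, and for real functions harmonic off $K$. Put
$$d_F(a,b)=\inf\{\operatorname{diam}F(\sigma):\sigma\text{ is a path in }W\text{ from }a\text{ to }b\}.$$

**Definition.** Points $a,b\in W\setminus K$ are *linked in $W$*, written $a\sim_Wb$, if there are an open set $W_0\Subset W$ containing them, an exponent $p\in(1,2)$ and a constant $C$ such that
$$d_F(a,b)\le C\|DF\|_{L^p(W_0\setminus K)}\qquad\text{for all }F\in\mathcal F(W_0).$$

The inequality persists, with a new constant, when $W_0$ or $p$ is increased. So $\sim_W$ is an equivalence relation, and it grows with $W$. A $K$-map $\varphi$ takes points linked in $W$ to points linked in $\varphi(W)$.

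Points in the same component of $W\setminus K$ are linked in $W$. Indeed, if $B(y,2r)\Subset W\setminus K$, integration over circles gives $\operatorname{diam}F(B(y,r))\le r^{-1}\int_{B(y,2r)}|DF|$.

**Lemma 2.2 (two contractions).** *Let $W$ be a domain with $\overline W\ne\hat{\mathbb C}$. Let $\varphi_1,\varphi_2:W\to W$ be $K$-maps whose images have disjoint closures contained in $W$. If $\varphi_i(a)\sim_Wa$ and $\varphi_i(b)\sim_Wb$ for $i=1,2$, then $a\sim_Wb$.*

*Proof.* Change coordinates so that $W$ is bounded. Choose $W_0,p,C$ that work for all four relations, with $\overline{\varphi_i(W)}\subset W_0$. Choose $\lambda\in(0,1)$ with $|\varphi_i'|\ge\lambda$ on $W_0$. Increase $p$ towards $2$, adjusting $C$, so that
$$\theta:=(2\lambda^{2-p})^{-1/p}<1.$$

For a word $w=i_1\dots i_n$, put $\varphi_w=\varphi_{i_1}\circ\dots\circ\varphi_{i_n}$. Let $F\in\mathcal F(W_0)$. Applying the hypothesis to $F\circ\varphi_w$ and changing variables gives
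$$d_F(\varphi_wa,\varphi_{wi}a)\le C\lambda^{-n(2-p)/p}\|DF\|_{L^p(\varphi_w(W_0)\setminus K)}.$$
The $2^n$ sets $\varphi_w(W_0)$ are disjoint. By Hölder's inequality, the average of the right side over words of length $n$ is at most $C\theta^n\|DF\|_{L^p(W_0\setminus K)}$. The same holds for $b$.

Sum along the prefixes of a word of length $N$, and average over such words. This gives
$$d_F(a,b)\le\frac{2C}{1-\theta}\|DF\|_{L^p(W_0\setminus K)}+\max_{|w|=N}\operatorname{diam}F(\varphi_w(W)).$$
The $\varphi_i$ uniformly contract the hyperbolic metric of $W$, and $F$ is uniformly continuous on their images. So the last term tends to $0$. ∎

A set $Z\subset\Omega$ is *finitely linked* if, for every $\varepsilon>0$, there is a finite set $A\subset\Omega$ such that each $y\in Z$ is linked in $B(y,\varepsilon)$ to a point of $A$.

A set $Y\subset\Omega$ is *linked at $x$* if every neighborhood $W$ of $x$ contains a neighborhood $W'$ of $x$ such that any two points of $Y\cap W'$ are linked in $W$.

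**Lemma 2.3.** *Let $x$ and $g_n$ be as in Lemma 2.1, and let $Z$ be finitely linked. If $Y\subset\Omega$ and $g_n^{-1}(Y)\subset Z$ for all large $n$, then $Y$ is linked at $x$.*

*Proof.* Put $Y_n=g_n^{-1}(Y)$. After passing to a subsequence we have $x_n\in\frac12B$, $Y_n\subset Z$, and $g_n(B)\Subset g_m(B)$ for $m<n$.

Only finitely many $\sim_B$-classes meet $Z\cap\frac12B$. Let $\mathcal C_n$ consist of those classes $X$ with $x_n\in\overline{X\cap Y_n}$. Every point of $Y_n$ close enough to $x_n$ lies in a member of $\mathcal C_n$.

The $K$-map $\varphi_{mn}=g_m^{-1}g_n:B\to B$ sends classes into classes. It sends the germ of $Y_n$ at $x_n$ onto the germ of $Y_m$ at $x_m$. It therefore induces a surjection $\pi_{mn}:\mathcal C_n\to\mathcal C_m$, and $\pi_{ln}=\pi_{lm}\pi_{mn}$.

Pass to a subsequence on which $\mathcal C_n=\mathcal C$ is constant, so that the $\pi_{mn}$ are permutations. Pass to a further subsequence on which $\pi_{1n}$ is constant for $n>1$, discard the first index, and renumber. Now every $\pi_{mn}$ is the identity.

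As $n\to\infty$, the sets $\varphi_{1n}(B)$ and $\varphi_{2n}(B)$ shrink to the distinct points $x_1$ and $x_2$. Lemma 2.2 shows that $\mathcal C$ has at most one member. Hence, for each $n$, all points of $Y$ close enough to $x$ are linked in $g_n(B)$. These sets shrink to $x$. ∎

## 3. From linking to removability

**Proposition 3.1.** *Suppose $\Omega$ is finitely linked. Let $D\supset K$ be a bounded open disc, and let $F\in\mathcal F(D)$ satisfy $DF\in L^p(D\setminus K)$ for all $p<2$. Then $F\in W^{1,1}_{\rm loc}(D)$.*

*Proof.* Let $\rho=1+|DF|$ on $D\setminus K$ and $\rho=0$ elsewhere. For $j\ge2$ put $p_j=2-1/j$ and $G_j=(M\rho^{p_j})^{1/p_j}$, where $M$ is the Hardy–Littlewood maximal operator. By the maximal theorem, $G_j$ is locally integrable.

*Step 1: loops.* Fix $x\in K\setminus E$, with $B=B(z,R)$ and $g_n$ as in Lemma 2.1. Choose a circle about $z$, of radius between $R/2$ and $2R/3$, that misses $E$. By Lemma 2.3 with $Y=Z=\Omega$, the set $\Omega$ is linked at every point of this circle.

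By compactness and the density of $\Omega$, there are points $a_0,\dots,a_N=a_0$ of $\Omega$ that follow the circle once around, such that $a_i$ and $a_{i+1}$ are linked in a disc of radius $R/20$ centered on the circle. Put $B'=\frac34B$ and concatenate paths in these discs. We obtain $p<2$ and $C$ with the following property. For every $\tilde F\in\mathcal F(B')$ and $\varepsilon>0$, some closed curve $\tau\subset B'$ winds once around $\frac13B$ and satisfies
$$\operatorname{diam}\tilde F(\tau)\le C\|D\tilde F\|_{L^p(B'\setminus K)}+\varepsilon .$$

Apply this to $\tilde F=F\circ g_n$ for large $n$, and put $\sigma=g_n(\tau)$. By Koebe's theorem there is $s\asymp|g_n'(z)|$ such that $\sigma\subset B(x,Cs)$ surrounds $B(x,5s)$ and
$$\operatorname{diam}F(\sigma)\le Cs^{1-2/p}\|\rho\|_{L^p(B(x,Cs))}.$$
The constants do not depend on $n$. Thus $K\setminus E=\bigcup_jK_j$, where $x\in K_j$ if, for arbitrarily small $s$, some closed curve $\sigma$ surrounds $B(x,5s)$ and satisfies
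$$\operatorname{diam}\sigma\le js,\qquad \operatorname{diam}F(\sigma)\le js\inf_{B(x,s)}G_j.$$

*Step 2: a covering.* Let $\eta>0$ be small. Since $K$ has area zero, there are open sets $O_j\supset K$ with $\sum_jj^2\int_{O_j}G_j<\eta/2$. For each $j$, the $5r$-covering lemma gives disjoint discs $B(x,s)\subset O_j$ as in Step 1, with $js<\eta$, whose fivefold enlargements cover $K_j$. Take the associated curves, and add a sufficiently small circle about each point of $E$.

We get closed curves $\sigma_i$ of diameter less than $\eta$ such that
$$\sum_i\operatorname{diam}\sigma_i\cdot\operatorname{diam}F(\sigma_i)<\eta.\tag{3.1}$$
Each $\sigma_i$ has a bounded complementary component $U_i$ meeting $K$, and the $U_i$ cover $K$.

*Step 3: lines.* For a horizontal line $L$, let $h_\eta(L)$ be the sum of $\operatorname{diam}F(\sigma_i)$ over the curves that meet $L$. By (3.1), the integral of $h_\eta$ over all such lines is less than $\eta$. Hence almost every $L$ has these properties: $h_{2^{-n}}(L)\to0$; the set $L\setminus K$ is dense in $L$; $\rho$ is integrable on $L$; and $F$ is locally absolutely continuous on $L\cap D\setminus K$.

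Fix such a line, points $a<b$ of $L\cap D\setminus K$, and $\eta<\operatorname{dist}(\{a,b\},K)$. Choose finitely many $U_i$ that meet $L$ and cover $K\cap[a,b]$. Using only these indices, put
$$T=\Big([a,b]\setminus\bigcup U_i\Big)\cup\bigcup\sigma_i .$$

We claim that the component $T_a$ of $a$ in $T$ contains $b$. Otherwise let $c<b$ be the last point of $[a,b]$ in $T_a$. Then $c\in\overline{U_i\cap(c,b)}$ for some $i$. Since $a\notin\overline{U_i}$, the set $T_a$ meets $\partial U_i\subset\sigma_i$, and so contains $\sigma_i$. Since $b\notin\overline{U_i}$, the curve $\sigma_i$ meets $(c,b)$. This contradicts the choice of $c$.

For $u=\operatorname{Re}F$ or $\operatorname{Im}F$, it follows that
$$|u(a)-u(b)|\le|u(T)|\le\int_{[a,b]}\rho+h_\eta(L),$$
where $|u(T)|$ is Lebesgue measure. Let $\eta=2^{-n}\to0$. By continuity, $F$ is absolutely continuous on $L\cap D$. Vertical lines are treated in the same way. ∎

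**Corollary 3.2.** *If $\Omega$ is finitely linked, then (3) and (4) hold.*

*Proof.* For (3), let $u$ be continuous and in $W^{1,2}(\mathbb C\setminus K)$. Let $v$ solve the Dirichlet problem in $D\setminus K$ with boundary values $u$, and put $v=u$ on $K$. The set $K$ is uniformly perfect [MR, P], hence regular for this problem, so $v$ is continuous. By the Dirichlet principle, $v\in W^{1,2}(D\setminus K)$. Proposition 3.1 and Lemma 2.1 give $v\in W^{1,2}(D)$. The function $u-v$ is continuous and vanishes on $K$, so truncation shows that it too lies in $W^{1,2}(D)$.

For (4), let $\Phi$ be a homeomorphism that is conformal off $\Psi(K)$. Normalize $F=\Phi\circ\Psi$ to fix $\infty$. Off $K$ we have $|DF|^2\le QJ_F$, where $Q$ is the dilatation of $\Psi$. The Jacobian $J_F$ is integrable on $D\setminus K$, and $Q$ lies in every $L^q$ with $q<\infty$. So $DF\in L^p(D\setminus K)$ for all $p<2$.

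By Proposition 3.1, $F$ is a $W^{1,1}$ homeomorphism. It has the same Beltrami coefficient as $\Psi$ almost everywhere. David homeomorphisms with the same coefficient differ by a Möbius map [AIM, Theorem 20.4.19]. ∎

## 4. Rational maps

**Proposition 4.1.** *For a geometrically finite rational map, (1) implies that $\Omega$ is finitely linked.*

### An absorbing set

Pass to an iterate so that all non-repelling periodic points are fixed and all parabolic multipliers equal $1$. Let $\Pi\subset E$ be the set of parabolic fixed points.

About each attracting fixed point take a small round disc that is mapped compactly into itself. At a point of $\Pi$, write $f(z)=z+cz^{q+1}+\cdots$ in a Möbius coordinate, and put $w=-1/(qcz^q)$. Then $w(f(z))=w(z)+1+o(1)$. Take the $q$ petals that make up $\{\operatorname{Re}w+|\operatorname{Im}w|>R\}$, with $R$ large.

Call these discs and petals $V_j$, and put $V=\bigcup V_j$ and $N=\hat{\mathbb C}\setminus V$. The sets $\overline{V_j}\setminus\Pi$ are disjoint, lie in $\Omega$, and are mapped into $V$. Each $\partial V_j\setminus\Pi$ is path connected. Every orbit in $\Omega$ enters $V$, and $f^{-1}(N)\subset N$. Thus
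$$\Omega=V\sqcup T_0\sqcup T_1\sqcup\cdots,\qquad T_n=f^{-n}\big(f^{-1}(V)\setminus V\big).$$
The sets $V$ and $T_n$ are semialgebraic. So each is a finite union of path-connected sets of any prescribed small diameter.

**Lemma 4.2.** *There are $r>0$ and $\varepsilon_n\to0$ such that every lift under $f^n$ of a path in $N$ of diameter at most $r$ has diameter at most $\varepsilon_n$.*

*Proof.* By compactness, it suffices to treat paths in $N$ that lie in a small disc $B_y$ about a given $y\in N$.

Suppose $y\notin\Pi$. A small disc about $y$ contains no postcritical point except possibly $y$. An orbit ending at $y$ visits each critical point at most once, because periodic critical points lie in $V$. So all pullbacks of this disc have bounded degree, and the Shrinking Lemma applies.

Suppose $y\in\Pi$, and let $h$ be the local inverse of $f$ fixing $y$. We have $\operatorname{Re}w(z)\to-\infty$ as $z\to y$ in $N$. Hence, if $B_y$ is small, the sets $h^k(N\cap B_y)$ stay in a prescribed neighborhood of $y$ and shrink to $y$.

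Consider the successive lifts of a path $\gamma\subset N\cap B_y$. They are $h\gamma,\dots,h^k\gamma$ until, possibly, the next lift lies in $B_{y'}$ for some $y'\in f^{-1}(y)\setminus\{y\}$. Note that $y'\notin\Pi$. If $n-k$ exceeds a large constant $n_0$, the $n$th lift is small by the first case. Otherwise it is a lift of $h^k\gamma$, with $k\ge n-n_0$, under an iterate of order at most $n_0$. It is then uniformly small for large $n$. ∎

### Good paths

Call a path $\gamma:[0,1]\to\hat{\mathbb C}\setminus E$ *admissible* if its endpoints lie in $\Omega$ and $\gamma^{-1}(K)$ is countable. A time $t$ is *good* if, for every neighborhood $W$ of $\gamma(t)$, there is a neighborhood $I$ of $t$ such that any two points of $\gamma(I)\cap\Omega$ are linked in $W$. Every time with $\gamma(t)\in\Omega$ is good. An admissible path is *good* if all its times are good.

The map $f$ is a local $K$-map near each point of the completely invariant set $K\setminus E$. Therefore images and lifts of good paths are good, as are their concatenations. By compactness and the density of $\gamma^{-1}(\Omega)$, the endpoints of a good path are linked in every open set containing the path.

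Let $Z\subset\Omega$ be the set of points joined to $V$ by a good path. Then $f(Z)\subset Z$.

**Lemma 4.3.** *The set $Z$ is finitely linked.*

*Proof.* Let $A_0\subset T_0$ consist of one point from each $\partial V_j\setminus\Pi$. Every $y\in Z\cap N$ is joined to $A_0$ by a good path in $N$. To see this, follow a good path until it first meets some $\overline{V_j}$, then continue along $\partial V_j\setminus\Pi$.

Let $\ell(\gamma)$ be the least number of subpaths of diameter at most $r$ into which $\gamma$ can be cut. Fix $m\ge1$ with $\varepsilon_m\le r/2$. If $\gamma\subset N$, any lift $\tilde\gamma$ under $f^m$ satisfies $\ell(\tilde\gamma)\le\lceil\ell(\gamma)/2\rceil$.

By the finite decomposition of $T_0,\dots,T_m$, there is an integer $c$ such that each point of $Z\cap(T_0\cup\dots\cup T_m)$ is joined to $A_0$ by a good path in $N$ with $\ell\le c$.

We claim that $\ell\le2c$ suffices for every $y\in Z\cap T_n$, and argue by induction on $n$. For $n>m$, take such a path from $f^m(y)\in Z\cap T_{n-m}$ and lift it starting at $y$. The lift is good, has $\ell\le c$, and ends in $Z\cap T_m$. A further path with $\ell\le c$ reaches $A_0$. This proves the claim.

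Now fix $k$, and let $y\in Z\cap T_n$ with $n\ge k$. Lifting the path from $f^k(y)$ joins $y$ to the finite set $f^{-k}(A_0)$ by a good path of diameter at most $2c\varepsilon_k$. The remaining set $V\cup T_0\cup\dots\cup T_{k-1}$ is a finite union of small path-connected subsets of $\Omega$. Taking $k$ large proves the lemma. ∎

*Proof of Proposition 4.1.* The image of a path contains an arc with the same endpoints. So, by (1), any two points of $\Omega$ are joined by an admissible path. It suffices to show that every admissible path $\gamma$ is good, since then $Z=\Omega$.

Suppose $\gamma$ is not good. The closure of its set of bad times is nonempty, compact and countable. It therefore has an isolated point $t$, which is itself a bad time. Choose $t_1<t<t_2$ with $\gamma(t_i)\in\Omega$ and with no other bad time in $[t_1,t_2]$. Choose $k$ with $f^k(\gamma(t_i))\in V$ for $i=1,2$.

Each point of $Y=\gamma([t_1,t_2])\cap\Omega$ is joined by a good path to $\gamma(t_1)$ or to $\gamma(t_2)$. Hence $f^n(Y)\subset Z$ for all $n\ge k$. The maps $g_n$ of Lemma 2.1 at $x=\gamma(t)$ are inverse branches of high iterates, so Lemmas 2.3 and 4.3 show that $Y$ is linked at $\gamma(t)$. Thus $t$ is good, a contradiction. ∎

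## 5. Kleinian groups

Replace $\Gamma$ by a torsion-free, orientation-preserving normal subgroup of finite index. This does not change $K$ or $E$. It does not change the clusters either: the smallest closed relation for the subgroup is invariant under the original group, and being nonelementary is unaffected by finite index.

We identify a class of components with its union $X$, and write $H_X$ for its stabilizer. We use two classical facts.

* **Ahlfors** (see [Ma]). The components $U$ of $\Omega$ form finitely many orbits. Each $H_U$ is finitely generated, with limit set $\Lambda(H_U)=\partial U$. In particular, $H_U$ is nonelementary.
* **Thurston** [Mo, Proposition 7.1]. Since $\Omega\neq\emptyset$, every finitely generated subgroup $H\le\Gamma$ is geometrically finite. Thus $(\mathbb H^3\cup\Omega(H))/H$ is a compact aspherical 3-manifold $M_H$ with some boundary annuli and tori removed.

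**Lemma 5.1.** *For each $\varepsilon>0$, only finitely many clusters have diameter greater than $\varepsilon$.*

*Proof.* *Step 1: building clusters in stages.* List all pairs of components, each pair infinitely often, and start with the equality relation. At stage $k$, consider the current classes $X,Y$ of the $k$th pair. If $X\ne Y$ and $H_X\cap H_Y$ is nonelementary, join $\gamma X$ to $\gamma Y$ for every $\gamma\in\Gamma$.

The union of these relations lies in every closed relation. It is itself closed, because a nonelementary group contains a two-generator nonelementary subgroup. So it is the cluster relation.

When $X$ and $Y$ are joined, the stabilizer of the new class is
$$H'=\langle H_X,H_Y\rangle\quad\text{if }Y\notin\Gamma X,\qquad H'=\langle H_X,g\rangle\quad\text{if }Y=gX.$$
Also $\overline X\cap\overline Y\supset\Lambda(H_X\cap H_Y)\neq\emptyset$. By induction, at each finite stage every class has a finitely generated stabilizer and a connected closure.

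*Step 2: a bound on area.* Put $b(H)=\dim_{\mathbb C}H^1(H,\mathfrak{sl}_2\mathbb C)$, using the adjoint action. A nonelementary group fixes no nonzero vector of $\mathfrak{sl}_2\mathbb C$. We claim that the sum of $b(H_X)$ over orbits of classes does not increase from stage to stage.

In the first case of Step 1, suppose a cocycle on $H'$ is the coboundary of $v$ on $H_X$ and of $v'$ on $H_Y$. Then $H_X\cap H_Y$ fixes $v-v'$, so $v=v'$ and the cocycle is a coboundary. Thus $b(H')\le b(H_X)+b(H_Y)$.

In the second case, suppose a cocycle $c$ on $H'$ vanishes on $H_X$. For $h\in H_X\cap gH_Xg^{-1}$, write $hg=gh'$ with $h'\in H_X$. The cocycle identity gives $h\cdot c(g)=c(g)$, so $c(g)=0$. Thus $b(H')\le b(H_X)$, and the claim follows.

For a finitely generated nonelementary $H\le\Gamma$, the manifold $M_H$ is homotopy equivalent to a finite 2-complex. The Euler characteristic with coefficients in $\mathfrak{sl}_2\mathbb C$ gives $-3\chi(M_H)\le b(H)$. By Gauss–Bonnet,
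$$\operatorname{area}(\Omega(H)/H)=-2\pi\chi(\partial M_H)=-4\pi\chi(M_H)\le\tfrac{4\pi}3b(H).$$
So the sum of $\operatorname{area}(\Omega(H_X)/H_X)$ over orbits of classes is at most a constant $A$ that does not depend on the stage.

*Step 3: counting.* Fix a finite stage and a small $\delta>0$, and let $X$ be a class of diameter greater than $6\delta$. Each component $U$ of $X$ has $\partial U\subset\Lambda(H_X)$, so it is also a component of $\Omega(H_X)$.

Suppose $\Lambda(H_X)$ has no three points at mutual distance at least $\delta$. Then it lies in at most two disjoint closed discs of radius at most $3\delta$. Since $\overline X$ is connected, $X$ meets the complement of these discs, and therefore contains it. That complement covers more than half the sphere, so at most one class is of this kind.

For the other classes, fix a disc $\Delta\Subset\Omega$ whose $\Gamma$-translates are disjoint. Comparison with a thrice-punctured sphere shows that $\Delta$ has hyperbolic area at least $c(\delta)>0$ in $\Omega(H_X)$. If $\gamma_1X_0,\dots,\gamma_nX_0$ are distinct such classes, then the discs $\gamma_i^{-1}\Delta$ embed disjointly in $\Omega(H_{X_0})/H_{X_0}$, each with area at least $c(\delta)$.

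So at every stage at most $1+A/c(\delta)$ classes have diameter greater than $6\delta$. The bound passes to the increasing union of the relations. ∎

**Proposition 5.2.** *Condition (1) implies that there is exactly one cluster.*

*Proof.* First, a point $x\in K\setminus E$ lies in the closure of at most one cluster. Suppose $x\in\overline X\cap\overline Y$, and take $\gamma_n$ as in the proof of Lemma 2.1. The diameters of $\gamma_nX$ and $\gamma_nY$ are bounded below. By Lemma 5.1, both sequences are constant after passing to a subsequence.

The elements $\gamma_n^{-1}\gamma_1$ then lie in $H_X\cap H_Y$, and show that $x$ is a limit point of this group. Limit points of elementary subgroups lie in $E$. So $H_X\cap H_Y$ is nonelementary, and $X=Y$.

Now let $\sigma$ be an arc given by (1). Call a time *regular* if it has a neighborhood $I$ such that $\sigma(I)\cap\Omega$ lies in one cluster. The irregular times form a countable compact set. If this set is nonempty, it has an isolated point $t$. The points of $\sigma\cap\Omega$ just before $t$ lie in one cluster, and so do those just after $t$. Both clusters accumulate at $\sigma(t)\in K\setminus E$, so they coincide, a contradiction. Hence all times are regular, and the endpoints of $\sigma$ lie in one cluster. ∎

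**Lemma 5.3.** *If there is one cluster, then any two points of $\Omega$ are linked in $\hat{\mathbb C}\setminus\{\xi\}$, for every $\xi\in K$.*

*Proof.* Write $a\approx b$ if $a$ and $b$ are linked in $\hat{\mathbb C}\setminus S$ for every finite $S\subset K$. This defines a $\Gamma$-invariant equivalence relation on components. It suffices to show that it is closed.

Let $X,Y$ be classes with $H_X\cap H_Y$ nonelementary, and let $S\subset K$ be finite. Choose loxodromic elements $h_1,h_2\in H_X\cap H_Y$ with four distinct fixed points $h_i^\pm$, such that the attracting points $h_i^+$ are not in $S$. Put $S'=S\cup\{h_1^-,h_2^-\}$. Choose discs $\Delta_i\ni h_i^+$ with $h_i(\Delta_i)\subset\Delta_i$, whose closures are disjoint and miss $S'$.

Any $a\in X$ is linked to $h_ia$ in a relatively compact open subset of $\hat{\mathbb C}\setminus\{h_i^-\}$. Applying a high power of $h_i$ gives $a_i\in X$ with $a_i\sim_{\Delta_i}h_ia_i$. Hence $a_i\sim_{\Delta_i}h_i^na_i$ for all $n\geq 0$. Choose $b_i\in Y$ in the same way.

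Take a domain $W\Subset\hat{\mathbb C}\setminus S'$ containing $\overline{\Delta_1}\cup\overline{\Delta_2}$, with $a_1\sim_Wa_2$ and $b_1\sim_Wb_2$. For large $n$ we have $h_i^n(W)\subset\Delta_i$, and both maps $h_i^n$ preserve the $\sim_W$-classes of $a_1$ and of $b_1$. Lemma 2.2 gives $a_1\sim_Wb_1$. So every point of $X$ is linked to every point of $Y$ in $\hat{\mathbb C}\setminus S$. Since $S$ was arbitrary, $X=Y$. ∎

**Proposition 5.4.** *If there is one cluster, then $\Omega$ is finitely linked.*

*Proof.* Use the ball model, with origin $o$. Let $\mathcal P$ be a finite-sided Dirichlet polyhedron, and put $T=\overline{\mathcal P}\cap\Omega$. The translates of $T$ cover $\Omega$. Since $\overline{\mathcal P}\cap K$ is finite, $T$ is semialgebraic. By convexity and local finiteness of the polyhedra, $\operatorname{diam}\gamma T\to0$ as $\gamma$ leaves finite sets.

Fix a finite symmetric generating set $\Sigma$, with word length $|\gamma|$, and a point $z_0\in T$. Let $A\subset\Omega$ be a finite set containing $z_0$, the set $\Sigma z_0$, and a point of each path component of $T$.

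By Lemma 5.3 and compactness of $K$, there is $\delta>0$ such that, for every $\xi$ close enough to $K$, all points of $A$ are linked in $\hat{\mathbb C}\setminus\overline B(\xi,\delta)$. For large $|\gamma|$, this applies to the radial projection $\xi$ of $\gamma^{-1}o$. Outside $B(\xi,\delta)$ we have
$$|\gamma'(\zeta)|=\frac{1-\|\gamma^{-1}o\|^2}{\|\zeta-\gamma^{-1}o\|^2}\le Ce^{-d(o,\gamma o)}\le C'|\gamma|^{-2}.$$
The last step is Floyd's inequality $d(o,\gamma o)\ge2\log|\gamma|-\text{const}$ for geometrically finite groups [F]. So the points of $\gamma A$ are linked in an open set of diameter $O(|\gamma|^{-2})$.

Fix a large $k$, and let $y\in\gamma T$ with $|\gamma|\ge k$. Join $y$ within $\gamma T$ to a point of $\gamma A$. Then pass through the points $\gamma_nz_0$, where $\gamma_n$ is the prefix of length $n$ of a shortest word for $\gamma$, for $n=|\gamma|,\dots,k$. This links $y$ to the finite set $\{\beta z_0:|\beta|=k\}$ inside a set of diameter at most
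$$\sup_{|\beta|\ge k}\operatorname{diam}\beta T+C\sum_{n\ge k}n^{-2}.$$
This bound tends to $0$ as $k\to\infty$. Each of the finitely many remaining tiles is a finite union of small path-connected subsets of $\Omega$. ∎

## 6. Proofs of the theorems

*Proof of Theorem A.* Assume (1). Then $\Omega$ is finitely linked, by Proposition 4.1 for maps and by Propositions 5.2 and 5.4 for groups. Corollary 3.2 gives (3) and (4). The implications (4) $\Rightarrow$ (5) $\Rightarrow$ (6) and (2) $\Rightarrow$ (1) are immediate.

Assume (3), and take disjoint closed discs in $\Omega$ containing the two given points. By Theorem N(i), the curves that join these discs and meet $K$ in a countable set have positive modulus. The curves through a given countable set have modulus zero. This proves (2).

Assume (6). The same argument, using Theorem N(ii), proves (2) for $h(K)$. Since (2) is topological, it holds for $K$. ∎

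*Proof of Theorem B.* Combine Propositions 5.2 and 5.4, Corollary 3.2 and Theorem A. ∎

*Proof of Theorem C.* The group $\Gamma$ is geometrically finite. It is the free product of its generating reflections, one for each vertex of $\mathcal G$. For a vertex set $A$, let $\Gamma_A$ be the subgroup generated by the corresponding reflections. It is nonelementary exactly when $|A|\ge3$.

The interstices of the packing, one for each face $\phi$, form a fundamental domain for $\Omega$ (see [LLM, §3]). Let $\Omega_\phi$ be the component containing the interstice of $\phi$. The $\Omega_\phi$ represent the distinct orbits of components. The stabilizer of $\Omega_\phi$ is $\Gamma_{A(\phi)}$, where $A(\phi)$ is the vertex set of $\phi$.

Each member of the list comes from a set $\beta$ of faces and has a vertex set $A(\beta)$. Put
$$X_\beta=\Gamma_{A(\beta)}\bigcup_{\phi\in\beta}\Omega_\phi .$$
By induction, each $X_\beta$ lies in one cluster. Indeed, if $|A(\beta)\cap A(\beta')|\ge3$, then the clusters containing $X_\beta$ and $X_{\beta'}$ have nonelementary common stabilizer. So they coincide, and this cluster is stabilized by $\Gamma_{A(\beta)\cup A(\beta')}$.

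When the procedure stops, the translates of the $X_\beta$ form an invariant partition of the components, and $X_\beta$ has stabilizer $\Gamma_{A(\beta)}$. We show that this partition is closed. Put $A=A(\beta)$ and $A'=A(\beta')$, and suppose that $H=\Gamma_A\cap g\Gamma_{A'}g^{-1}$ is nonelementary.

The group $H$ preserves the subtrees of the Cayley tree with vertex sets $\Gamma_A$ and $g\Gamma_{A'}$. If these were disjoint, $H$ would fix the vertex of the first that is nearest to the second. This is impossible, because the action on vertices is free. So we may take $g\in\Gamma_A$, and then $H=g\Gamma_{A\cap A'}g^{-1}$. Hence $|A\cap A'|\ge3$. Since the procedure has stopped, $\beta=\beta'$ and $gX_{\beta'}=X_\beta$.

The clusters are therefore exactly the translates of the $X_\beta$, whatever the order of merging. There is one cluster precisely when $\mathcal G$ collapses, and Theorem B applies.

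For 2-connected $\mathcal G$, let $f$ be the critically fixed anti-rational map given by [LLM, Theorem 1.1]. The surgery of [LLMM], in the general form [LMMN, Theorem B], provides a David homeomorphism of the sphere taking the Julia set of $f$ onto the limit set. Hence condition (2) holds for both sets or for neither. Conditions (4)–(6) give the remaining assertions. ∎
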